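\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cW}{\mathcal W}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\bt}{\mathbf t}
\newcommand{\bm}{\mathbf m}
\newcommand{\bv}{\mathbf v}
\newcommand{\bs}{\mathbf s}
\newcommand{\bc}{\mathbf c}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\var}{var}

\title[Exact asymptotics for power-free words]{Exact asymptotics for square-free and other power-free words}
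\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the number of square-free words of length $n$ over three letters is $c\al^n$, up to an exponentially smaller error, and that the square-free shift has a unique measure of maximal entropy. The same holds for every power-free language of exponential growth with exponent at least $2$, including the binary cube-free words. For smaller exponents, we show that exponential growth always has order $n^d\al^n$ for an integer $d$. We treat these languages as open dynamical systems, and use cones of time-dependent aperture where one would usually assume transitivity or specification.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A word is square-free if it does not contain two consecutive copies of a nonempty word. Thue \cite{Thue} showed that there are arbitrarily long square-free words over three letters. Counting them, and counting the words that avoid other powers, is a classical problem surveyed in \cite{ShurSurvey}. The number $C_n$ of ternary square-free words of length $n$ grows exponentially \cite{Brandenburg}, and its growth rate $\al\approx1.30176$ is known to several decimal places \cite{Kolpakov,ShurSurvey}. However, the growth rate determines $C_n$ only up to a factor $e^{o(n)}$. The series analysis of Richard and Grimm \cite{RichardGrimm}, following \cite{BEG}, predicts that $C_n\sim c\al^n$ with $c\approx12.7$. We know of no earlier proof of this, or even of a polynomial bound on $C_n/\al^n$.

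For a language with finitely many forbidden words, such questions reduce to Perron--Frobenius theory. A power-free language has infinitely many, its subshift has no periodic points, and some of its words, such as $0102010$ in the ternary square-free case, cannot be extended at all. The closest results we know require the forbidden words to be few in comparison with the size of the alphabet. Under conditions of this kind, Bui and Rosenfeld \cite{BuiRosenfeld} proved that $C_n/\al^n$ is bounded, with applications to power-free words over large enough alphabets, and Pavlov \cite{Pavlov} proved uniqueness of the measure of maximal entropy. In another direction, Petrova and Shur \cite{PetrovaShur} and Rukavicka \cite{Rukavicka} showed that extendable words can be connected to each other in many power-free languages. Their results do not count the connections, and do not include ternary square-free words.

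Here we prove the predicted asymptotics for all exponents $\beta\ge2$, with no condition on the alphabet beyond exponential growth. Our use of cones resembles the method of Atnip, Froyland, Gonz\'alez-Tokman and Vaienti \cite{AFGV} for non-transitive open interval maps, which builds on \cite{Kifer,LM}. In their Lasota--Yorke inequality, the weak term is the size of the \emph{image} under the transfer operator. No conformal measure or covering property is needed in advance, and the aperture of the invariant cones solves an affine recursion which contracts only on average. Our inequality and recursion have a similar form, with total mass in place of their essential infimum, and with a variation that measures how predictable the end of a word is. They count contiguous non-full branches, while we count contiguous long repetitions.

The results are as follows. Power-free languages are defined in \S\ref{S:setting}, and the proofs are assembled in \S\ref{S:main}.

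\begin{thm}
Let $C_n$ be the number of $\beta$-free (or $\beta^+$-free) words of length $n$ over a finite alphabet, where $\beta>1$. Assume that $\al=\lim C_n^{1/n}>1$.
\begin{enumerate}[(i)]
\item The series $\sum C_n\zeta^n$ extends meromorphically to $|\zeta|<\al^{-(\beta+1)/(2\beta)}$. There is an integer $d\ge0$ such that $C_n/(n^d\al^n)$ is bounded away from $0$ and $\infty$.
\item If $\beta\ge2$, there are $c\ge1$ and $0<\vartheta<1$ such that
\[
C_n=c\,\al^n\bigl(1+O(\vartheta^n)\bigr),
\]
and the associated subshift has a unique measure of maximal entropy.
\end{enumerate}
\end{thm}

Part (ii) covers square-free words over three or more letters, and binary words for every exponent above $7/3$. For $\beta<2$ we prove only (i), and do not decide whether $d=0$. The only computer-assisted input is Kolpakov's published lower bound for $\al$, which is used for ternary square-free words.

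The role of transitivity is played by the \emph{exit systems} of Definition~\ref{def:exit}. They allow most pairs of words to be joined after a bounded number of letters is deleted. We construct them in \S\ref{S:examples}. The ideas of continuing a word with a suffix of the Thue--Morse word, or with a word that omits one letter, come from \cite{PetrovaShur} and \cite{Rukavicka} respectively. Ternary square-free words need a different construction, given in \S\ref{S:ternary}.

\section{Notation and setting}\label{S:setting}

Fix an alphabet of $k\ge2$ letters and a real number $\beta>1$. Positions in a word start at $0$, and $u_{[i,j)}=u_i\cdots u_{j-1}$. We write $u^R$ for the reversal of $u$, and $u^{(K)}$ for its suffix of length $K$. A word has \emph{period} $p\ge1$ if any two of its letters at distance $p$ agree. A \emph{repetition of period $p$} is a word with period $p$ and length at least $\beta p$. In the $\beta^+$ variant, the length must exceed $\beta p$. All our arguments apply to both variants.

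Let $\cW$ be the set of finite words with no repetition as a factor. It is closed under factors, reversal and permutations of the alphabet. Let $\cW_n$ consist of its words of length $n$, and let $C_n=\#\cW_n$. Since $C_{m+n}\le C_mC_n$, the limit $\al=\lim C_n^{1/n}$ exists, and
\[
\rho_n:=C_n\al^{-n}\quad\text{satisfies}\quad 1\le\rho_n=e^{o(n)}.
\]
We always assume $\al>1$. An infinite word is \emph{admissible} if all its factors belong to $\cW$. The bi-infinite admissible words form a subshift $X$. It is a decreasing intersection of subshifts of finite type whose entropies tend to $\log\al$, so its entropy is $\log\al$.

A word is \emph{forbidden} if it is not in $\cW$ but all its proper factors are. Let $\cF_l$ be the set of forbidden words of length $l$. Such a word is a repetition of some period $p$ with $\beta p\le l\le\beta p+1$, and it is determined by $l$ and its first $p$ letters. Hence
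\begin{equation}\label{eq:forb}
\limsup_{l\to\infty}(\#\cF_l)^{1/l}\le\gamma:=\al^{1/\beta}<\al.
\end{equation}

The transfer operator acts on functions on $\cW$ by
\[
\cL f(u)=\sum_{a:\ ua\in\cW}f(ua),
\]
so that $C_n=\cL^n1(\emptyset)$. Its dual sends $\nu:\cW_n\to[0,\infty)$ to the function $\cL^*\nu(ua)=\nu(u)$ on $\cW_{n+1}$. We write $|\nu|=\sum_u\nu(u)$.

We quote three known results.
\begin{enumerate}[(Q1)]
\item Let $\mu(0)=01$ and $\mu(1)=10$, and let $\bm=0110100110010110\cdots$ be the Thue--Morse word, fixed by $\mu$. A factor of $\bm$ with period $p$ has length at most $2p$. Every factor recurs with bounded gaps, and the set of factors is closed under $\mu$, reversal and complement. The factors $00$ and $11$ start only at odd positions. For even $J$, the words $\mu^J(0)$ and $\mu^J(1)$ are palindromes \cite{Thue,Lothaire}.
\item If $\beta\ge2$, then $\al>1$ exactly when $k\ge3$, or when $k=2$ and every repetition of period $p$ is longer than $7p/3$ \cite{Brandenburg,KS}.
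\item For ternary square-free words, $\al>1.301$ \cite{Kolpakov}.
\end{enumerate}

For a binary word $y$, define a ternary word by $(\partial y)_i=1+y_{i+1}-y_i$, and let
\[
\bv=\partial\bm=210201\,21012021020\cdots.
\]
This classical word is square-free. Indeed, a square of period $p$ in $\bv$ makes $\bm_{i+p}-\bm_i$ constant for $p+1$ consecutive values of $i$. The constant is $0$ because $\bm$ is binary, and this contradicts (Q1). The word $\bv$ contains neither $010$ nor $212$. Its factors recur, and they are closed under reversal and under the exchange of $0$ and $2$.

\section{Basic estimates}

\subsection{Variation estimates and a Lasota--Yorke inequality}
Fix $1<\tau<\al$. For $\nu:\cW_n\to[0,\infty)$, extended by zero to all words of length $n$, let
\[
\var(\nu)=\sum_{r=0}^n\tau^r\sum_{x\in\cW_{n-r}}\ \max_{|y|=r}\nu(xy).
\]
The inner sum is the largest mass on which the last $r$ letters can be predicted from the earlier ones. In $\var(\cL^*\nu)$, the term $r=0$ equals $|\cL^*\nu|$. Each term with $r\ge1$ is at most $\tau$ times the term $r-1$ of $\var(\nu)$. Thus
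\begin{equation}\label{eq:LY}
\var(\cL^*\nu)\le\tau\var(\nu)+|\cL^*\nu|.
\end{equation}

\subsection{Contiguous long repetitions}\label{S:contiguous}
Given $N\ge2$, call a forbidden word \emph{long} if its length exceeds $N$. Let $\cW^N$ be the set of words with no forbidden factor of length at most $N$. Call a word \emph{covered} if each of its positions lies in an occurrence of a long forbidden word.

\begin{lemma}\label{lem:covered}
For $0<s<(\al\gamma)^{-1/2}$ and large $N$, the sum of $s^{|y|}$ over all covered $y\in\cW^N$ is finite.
\end{lemma}

\begin{proof}
Let $\delta=(\al/\gamma)^{1/2}>1$, so that $s\al/\delta=s\delta\gamma<1$. The growth rate of $\cW^N$ is at most $C_N^{1/N}$. Hence $G_N=\sum_{y\in\cW^N}(s/\delta)^{|y|}$ is finite for large $N$, and it is non-increasing in $N$. By \eqref{eq:forb}, $H_N=\sum_{l>N}\#\cF_l\,(s\delta)^l$ tends to $0$. Take $N$ so large that $G_NH_N<1$.

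A minimal cover by intervals splits into two families of disjoint intervals. So a covered $y\in\cW^N$ can be written as $y_0z_1y_1\cdots z_ry_r$, where the $y_i$ lie in $\cW^N$, the $z_i$ are long forbidden words, and $\sum|z_i|\ge|y|/2$. Then
\[
s^{|y|}\le\prod_i(s/\delta)^{|y_i|}\prod_i(s\delta)^{|z_i|},
\]
and the sum in question is at most $G_N\sum_r(G_NH_N)^r$.
\end{proof}

The next lemma is the cluster expansion of Goulden and Jackson \cite{GJ}, together with the cancellation behind Anick's chains \cite{Anick}.

\begin{lemma}\label{lem:cluster}
There is a function $\chi$ from nonempty words to $\{0,\pm1\}$, supported on single letters and covered words, such that for every $x\in\cW^N$,
\[
\mathbf 1_{\cW}(x)=\sum_{x=y_1\cdots y_r}\chi(y_1)\cdots\chi(y_r).
\]
\end{lemma}

\begin{proof}
Put $\chi=1$ on letters. For $|y|\ge2$, list the intervals $I_1,\dots,I_m$ at which long forbidden words occur in $y$. None contains another, so we may order them with both endpoints increasing. A \emph{chain} is a subsequence in which consecutive intervals intersect. Let $\chi(y)$ be the sum of $(-1)^{\#S}$ over the chains $S$ that cover $y$. The identity follows from inclusion--exclusion over sets of occurrences in $x$, on splitting each set into maximal chains.

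It remains to bound $\chi(y)$ when $y$ is covered. Let $f(i)$ be the signed count of chains from $I_1$ to $I_i$, so that $\chi(y)=f(m)$. Put $S(i)=f(1)+\dots+f(i)$. Then $S(0)=0$ and $S(1)=-1$. For $i\ge2$, let $j\le i$ be the least index such that $I_j$ meets $I_i$. Then $f(i)=-(S(i-1)-S(j-1))$, which gives $S(i)=S(j-1)$. By induction $S$ takes values in $\{0,-1\}$, and so $|f(m)|\le1$.
\end{proof}

\section{Invariant cones and exit systems}\label{S:cones}

For $a\ge1$, consider the cone
\[
\cC_a=\{\nu\ge0:\ \var(\nu)\le a|\nu|\}.
\]
Let $\nu_n$ be the constant function $1$ on $\cW_n$, so that $\cL^*\nu_n=\nu_{n+1}$. By \eqref{eq:LY}, we have $\nu_n\in\cC_{a_n}$, where $a_0=1$ and
\[
a_{n+1}=c_na_n+1,\qquad c_n=\tau C_n/C_{n+1}.
\]
This is the counterpart of the equation for the random apertures in \cite{AFGV}. We do not know that $c_n<1$, but the averages of $\log c_n$ tend to $\log(\tau/\al)<0$. The solution is
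\begin{equation}\label{eq:aperture}
a_n=\sum_{r=0}^n(\tau/\al)^r\,\rho_{n-r}/\rho_n.
\end{equation}
We use the cones through the following lemma.

\begin{lemma}\label{lem:labels}
Let $U\subset\cW_n$. Suppose that each $u\in U$ can be recovered from some $r\ge r_0$, the prefix $u_{[0,n-r)}$, and a label from a set of size $K_r$. Then
\[
\#U\le a_nC_n\sup_{r\ge r_0}K_r\tau^{-r}.
\]
\end{lemma}

\begin{proof}
For given $r$ and a given label, each prefix yields at most one word. Hence $\#U\le\sum_{r\ge r_0}K_r\sum_x\max_y\nu_n(xy)$, which is at most $\var(\nu_n)\sup_{r\ge r_0}K_r\tau^{-r}$.
\end{proof}

For the rest of this section, and in \S\ref{S:densities}, we assume $\beta\ge2$. Given one-sided infinite words $\bt$ and $\bt'$, a \emph{$T$-connector from $\bt$ to $\bt'$} is a word $M\in\cW$ with two properties. It begins with $\bt_{[0,T)}$ and ends with $(\bt'_{[0,T)})^R$. Moreover, every prefix or suffix of $M$ with period $p$ has length at most $(\beta-\frac13)p+14$.

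\begin{definition}\label{def:exit}
An \emph{exit system} is a finite set $\cT$ of one-sided infinite admissible words, each with a chosen nonempty prefix called its \emph{head}, satisfying the following conditions.
\begin{enumerate}[(E1)]
\item The words in $\cW$ that contain no head have growth rate less than $\al$.
\item There is a set of \emph{exceptional} words, with boundedly many of each length, for which the following holds. Let $x$ be non-exceptional, let $\bt\in\cT$, and let $\ell$ be at least the length of the head of $\bt$. If $x\bt_{[0,\ell)}\in\cW$ and $x\bt_{[0,\ell+1)}$ ends with a repetition $z$ of period $p$, then $|z|\ge p+\ell+1$.
\item For all $\bt,\bt'\in\cT$ and all $T$, there are permutations $g_1=\mathrm{id},g_2,g_3,g_4$ of the alphabet and $T$-connectors $M_i$ from $\bt$ to $g_i\bt'$, not necessarily distinct, such that the differences $|M_i|-|M_j|$ have greatest common divisor $1$.
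\end{enumerate}
\end{definition}

Condition (E2) says that whenever a repetition stops us from following $\bt$, a longer prefix of $\bt$ appears further to the left. From now on we assume that $\cW$ has an exit system, and we choose $\tau$ larger than the growth rate in (E1).

\subsection{Reaching the exit system}
An \emph{exit} of $u\in\cW$ is a pair $(x,\bt)$ such that $x$ is a prefix of $u$, $\bt\in\cT$, and $x\bt$ is admissible. Its \emph{depth} is $|u|-|x|$.

\begin{lemma}\label{lem:descent}
For all $a,\ep>0$ there is $R_1$ with the following property. If $n$ is large and $a_n\le a$, then all but $\ep C_n$ words in $\cW_n$ have an exit of depth at most $R_1$.
\end{lemma}

\begin{proof}
By (E1) and Lemma~\ref{lem:labels}, there is $R_0$ such that all but $\ep C_n/3$ words contain a head among their last $R_0$ letters. Let $u$ be such a word, and write $u=x_1u'$, where $|u'|\le R_0$ and $u'$ begins with the head of $\bt$.

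We construct shorter and shorter prefixes $x_j$ of $u$, each of which can be followed in $\cW$ by the head of $\bt$. Stop if $x_j\bt$ is admissible or if $x_j$ is exceptional. Otherwise, let $\ell_j$ be maximal with $x_j\bt_{[0,\ell_j)}\in\cW$. Then $x_j\bt_{[0,\ell_j+1)}$ ends with a repetition $z$ of some period $p_j$. By (E2) and the maximality of $\ell_j$,
\[
p_j+\ell_j+1\le|z|\le\beta p_j+1.
\]
Let $x_{j+1}$ be $x_j$ with its last $p_j$ letters deleted. By periodicity, $x_{j+1}\bt_{[0,\ell_j+1)}$ is a prefix of $x_j\bt_{[0,\ell_j)}$, so it belongs to $\cW$. Therefore the $\ell_j$ increase strictly, and $j\le\ell_j\le\beta p_j$.

The deleted letters are determined by $x_{j+1}$, $\bt$, $p_j$ and $\ell_j$. To see this, number them from $0$. For $i\le\ell_j$, letter $i$ is $\bt_i$. For $i>\ell_j$, the position $p_j$ places to its left lies in $x_{j+1}$, and it lies in $z$ because $|z|\ge2p_j$. So letter $i$ is a copy of a letter of $x_{j+1}$.

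Let $R_1>R_0$. Suppose that $r=n-|x_{J+1}|>R_1$ for some $J$. Since $\sum_{j\le J}p_j\le r$, we have $J\le\sqrt{2\beta r}$. The word $u$ can be recovered from $x_{J+1}$ and the label $(\bt,u',(p_j,\ell_j)_{j\le J})$. There are $e^{O(\sqrt r\log r)}$ such labels. By Lemma~\ref{lem:labels}, this case concerns at most $\ep C_n/3$ words once $R_1$ is large.

Every other word under consideration has an exit of depth at most $R_1$, or an exceptional prefix of length at least $n-R_1$. The number of words of the second kind is bounded independently of $n$, while $C_n\to\infty$.
\end{proof}

\subsection{Joining two words}

\begin{lemma}\label{lem:glue}
For all $a,\ep>0$ there is $R$ with the following property. Let $m,n$ be large, with $a_m,a_n\le a$. For all but $\ep C_mC_n$ pairs $(u,v)\in\cW_m\times\cW_n$, there are words
\[
\Gamma_i=x\,M_i\,g_i(y)\in\cW,\qquad i=1,\dots,4.
\]
Here $x$ is a prefix of $u$ and $y$ is a suffix of $v$, each obtained by deleting at most $R$ letters. The $g_i$ are permutations with $g_1=\mathrm{id}$. The $M_i$ have length at most $R$, and the differences of their lengths have greatest common divisor $1$.
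\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:descent} to $u$ and $v^R$. For all but $\ep C_mC_n/2$ pairs, we obtain exits $(x,\bt)$ of $u$ and $(y^R,\bt')$ of $v^R$, both of depth at most $R_1$. Let $T$ be large. Fix connectors as in (E3) for each pair in $\cT\times\cT$, and use them to define the $\Gamma_i$.

Suppose that $\Gamma_i$ contains a forbidden word $z$ of period $p$. It does not lie in $M_i$, so it meets $x$ or $g_i(y)$. The definition of an exit then forces $|z|>T$, so $p\ge(T-1)/\beta$. The part of $z$ inside $M_i$ is a prefix or a suffix of $M_i$. Hence at least $p/3-14$ letters of $z$ lie outside $M_i$. For large $T$, at least $p/7$ of them lie on one side. By symmetry, assume that $j\ge p/7$ of them lie in $x$.

Since $|z|\ge2p$, each letter of $z$ equals a letter of $z$ at distance $p$. For each of the last $\min(j,p)$ letters of $x$, this partner lies either in $M_ig_i(y)$ or in the rest of $x$. Put $r=\min(j,p)+m-|x|$, so that $r\ge p/7$. For fixed $v$, the word $u$ can be recovered from $u_{[0,m-r)}$ and a label listing $\bt,\bt',i,|y|,p,j,|z|$ and the letters deleted from $u$. There are $O(r^3)$ labels, with a constant that depends on $R_1$ but not on $T$. Since $r\ge(T-1)/(7\beta)$, Lemma~\ref{lem:labels} bounds the proportion of such pairs by $\ep/4$ once $T$ is large. Finally, take $R$ larger than $R_1$ and than the lengths of the chosen connectors.
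\end{proof}

\begin{remark}\label{rmk:mult}
The length of $\Gamma_i$ is within $2R$ of $m+n$. For given $m$ and $n$, a word arises as some $\Gamma_i$ from at most $Q$ pairs $(u,v)$, where $Q$ depends only on $R$ and $k$.
\end{remark}

\section{Construction of equivariant densities}\label{S:densities}

We first bound the apertures at all times. We then construct eigenfunctions of $\cL$ and rule out periodicity.

\subsection{Uniform apertures}

\begin{lemma}\label{lem:bounded}
The number $\Lambda=\sup_n\rho_n$ is finite. Consequently $\sup_na_n<\infty$.
\end{lemma}

\begin{proof}
Suppose that $\rho_n$ is unbounded, and let $\rho_N^*=\max_{n\le N}\rho_n$. If $\rho_n=\rho_n^*$, then \eqref{eq:aperture} gives $a_n\le(1-\tau/\al)^{-1}$. For large $n$ of this kind, Lemma~\ref{lem:glue} with $\ep=\frac12$ and Remark~\ref{rmk:mult} give
\[
\tfrac12C_n^2\le Q\sum_{|j|\le2R}C_{2n+j}.
\]
Hence there is $c_0>0$ such that $\rho^*_{2N+2R}\ge c_0(\rho^*_N)^2$ for all large $N$. Choose a large $N$ with $c_0\rho_N^*\ge2$, and let $N_j=2^j(N+2R)-2R$. By induction, $c_0\rho^*_{N_j}\ge2^{2^j}$. This contradicts $\rho_n=e^{o(n)}$. The bound on $a_n$ now follows from \eqref{eq:aperture} and $\rho_n\ge1$.
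\end{proof}

\subsection{Peripheral eigenfunctions}

\begin{lemma}\label{lem:aperiodic}
Let $|\omega|=1$. If the averages $\frac1N\sum_{n<N}\omega^{-n}\rho_n$ converge to a nonzero limit, then $\omega=1$.
\end{lemma}

\begin{proof}
We have $0\le\al^{-n}\cL^n1\le\Lambda$. By a diagonal argument, the functions
\[
\frac1N\sum_{n<N}(\omega\al)^{-n}\cL^n1
\]
converge pointwise along a subsequence to a function $h$. It is invariant under permutations of the alphabet, and
\[
|h|\le\Lambda,\qquad\cL h=\omega\al h,\qquad h(\emptyset)\ne0.
\]

\emph{Dependence on remote letters.} Let $m\ge K$. The difference $\cL^n1(u^{(K)})-\cL^n1(u)$ counts the words $v$ of length $n$ with $u^{(K)}v\in\cW$ and $uv\notin\cW$. For such $v$, some forbidden factor of $uv$ contains $u^{(K)}$ and extends beyond it on both sides. If this factor has length $l$, it has at most $l$ possible positions, and the parts of $uv$ before and after it belong to $\cW$. Summing over $u\in\cW_m$ and passing to the limit, we get
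\begin{equation}\label{eq:local}
\al^{-m}\sum_{u\in\cW_m}|h(u)-h(u^{(K)})|\le\Lambda^2\sum_{l>K}l\,\#\cF_l\,\al^{-l}.
\end{equation}
By \eqref{eq:forb}, the right side tends to $0$ as $K\to\infty$.

\emph{Phases along a word.} Let $D_m=\al^{-m}\sum_{u\in\cW_m}|h(u)|$. Define $\theta(u)$, of modulus $1$, by $\omega^{-|u|}h(u)=\theta(u)|h(u)|$, with $\theta(u)=1$ if $h(u)=0$. For $m'\ge m$, the eigenvalue equation gives
\[
\al^{-m'}\sum_{u\in\cW_{m'}}|h(u)|\,\theta(u)\,\overline{\theta(u_{[0,m)})}=D_m.
\]
Taking real parts yields
\begin{equation}\label{eq:phase}
\al^{-m'}\sum_{u\in\cW_{m'}}|h(u)|\,\bigl|\theta(u)-\theta(u_{[0,m)})\bigr|^2=2(D_{m'}-D_m).
\end{equation}
Thus $D_m$ is non-decreasing. It is also bounded, so the right side of \eqref{eq:phase} tends to $0$ as $m\to\infty$, uniformly in $m'\ge m$.

\emph{Comparison of connectors.} Choose $u$ and $v$ independently and uniformly from $\cW_n$. Since $D_n\ge D_0>0$ and $h$ is bounded, there is $\delta>0$ such that $|h(v)|\ge\delta$ with probability at least $\delta$, for every $n$. Apply Lemma~\ref{lem:glue} with $\ep=\delta/2$. With probability at least $\delta/2$, the words $\Gamma_i$ exist and $|h(v)|\ge\delta$. We work on this event and let $n\to\infty$.

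By Remark~\ref{rmk:mult}, the law of each $\Gamma_i$ gives mass at most $Q\al^{-2n}$ to any word, and is supported on lengths within $2R$ of $2n$. For $K=\lfloor n/2\rfloor$ we have $\Gamma_i^{(K)}=g_i(v^{(K)})$. So \eqref{eq:local} and permutation invariance give $h(\Gamma_i)-h(v)\to0$ in probability. All the $\Gamma_i$ begin with $u_{[0,n-R)}$, so \eqref{eq:phase} gives $\theta(\Gamma_i)-\theta(u_{[0,n-R)})\to0$ in probability. It follows that
\[
\omega^{|M_i|-|M_j|}\to1\quad\text{in probability, for all }i,j.
\]
The exponents range over a finite set. Hence, for large $n$ and some pair $(u,v)$, all these powers equal $1$. The exponents have greatest common divisor $1$, so $\omega=1$.
\end{proof}

\section{Main results}\label{S:main}

\subsection{Meromorphic continuation}
The first result holds for every $\beta>1$ and does not need an exit system.

\begin{theorem}\label{thm:mero}
The series $\sum C_n\zeta^n$ extends meromorphically to $|\zeta|<(\al\gamma)^{-1/2}$. There is an integer $d\ge0$ such that $\rho_n/n^d$ is bounded away from $0$ and $\infty$.
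\end{theorem}

\begin{proof}
Fix $s<(\al\gamma)^{-1/2}$, and take $N$ as in Lemma~\ref{lem:covered}. The \emph{state} $\sigma(x)$ of $x\in\cW^N$ is its suffix of length $\min(|x|,N-1)$. For $x\in\cW^N$, we have $xy\in\cW^N$ if and only if $\sigma(x)y\in\cW^N$. Define a finite matrix, indexed by states, by
\[
F(\zeta)_{x,x'}=\sum_{y:\ xy\in\cW^N,\ \sigma(xy)=x'}\chi(y)\,\zeta^{|y|}.
\]
By Lemmas~\ref{lem:covered} and~\ref{lem:cluster}, $F$ is holomorphic on $|\zeta|<s$, with $F(0)=0$, and near $0$,
\[
\sum_nC_n\zeta^n=\sum_{x'}\bigl((I-F(\zeta))^{-1}\bigr)_{\emptyset,x'}.
\]
Cramer's rule gives the continuation.

The radius of convergence of the series is $1/\al<(\al\gamma)^{-1/2}$. So there are finitely many poles on the circle $|\zeta|=1/\al$, and at least one. Subtracting their principal parts gives
\begin{equation}\label{eq:expansion}
\rho_n=\sum_{\omega}P_\omega(n)\,\omega^n+O(\vartheta^n),\qquad 0<\vartheta<1,
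\end{equation}
where the $P_\omega$ are nonzero polynomials, indexed by finitely many $\omega$ of modulus $1$. Let $d$ be their largest degree. Then $\rho_n/n^d=\phi(n)+o(1)$ for a nonzero trigonometric polynomial $\phi$, which gives the upper bound. By almost periodicity, $|\phi|$ is bounded below on a set of integers with bounded gaps. The inequality $C_{n+j}\le k^jC_n$ extends the lower bound to all $n$.
\end{proof}

\subsection{Exact asymptotics and the measure of maximal entropy}

\begin{theorem}\label{thm:exact}
Assume that $\beta\ge2$ and that $\cW$ has an exit system. Then $\rho_n=c+O(\vartheta^n)$ for some $c\ge1$ and $0<\vartheta<1$, and $X$ has a unique measure of maximal entropy.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:bounded}, $d=0$, so the $P_\omega$ in \eqref{eq:expansion} are nonzero constants. Each $P_\omega$ is the limit of $\frac1N\sum_{n<N}\omega^{-n}\rho_n$. By Lemma~\ref{lem:aperiodic}, only $\omega=1$ occurs. This proves the first claim.

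Every subshift has a measure of maximal entropy. By ergodic decomposition, it suffices to rule out two distinct ergodic ones, $\eta_1$ and $\eta_2$. Choose a word $w$ whose cylinder has different measures $f_1\ne f_2$ under them. By the ergodic theorem, there are sets $U_n^i\subset\cW_n$ in whose words $w$ occurs $nf_i+o(n)$ times, uniformly, and whose cylinders have total $\eta_i$-measure $\pi\ge\frac12$. As in Bowen \cite{Bowen}, the entropy of the partition into $n$-cylinders gives
\[
n\log\al\le\log2+\pi\log\#U_n^i+(1-\pi)\log(\Lambda\al^n).
\]
Thus $\#U_n^i\ge\al^n/(4\Lambda)\ge\delta C_n$, where $\delta=1/(4\Lambda^2)$.

Apply Lemma~\ref{lem:glue} with $\ep=\delta^2/2$. Fix $q$, and let $N$ be large. For $j=1,\dots,q$, put $m=\lfloor jN/(q+1)\rfloor$, and form the words $\Gamma_1$ from pairs in $U_m^1\times U^2_{N-m}$. By Remark~\ref{rmk:mult}, we obtain at least $\delta^2\al^N/(2Q)$ words, with lengths within $2R$ of $N$. In these words, $w$ has frequency
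\[
\frac{jf_1+(q+1-j)f_2}{q+1}+o(1).
\]
So the $q$ families are disjoint for large $N$. Since $Q$ and $R$ do not depend on $q$, this contradicts $C_n\le\Lambda\al^n$ when $q$ is large.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Part (i) is Theorem~\ref{thm:mero}. By (Q2), Propositions~\ref{prop:spare}, \ref{prop:binary} and~\ref{prop:ternary} below provide an exit system whenever $\beta\ge2$ and $\al>1$. So part (ii) follows from Theorem~\ref{thm:exact}.
\end{proof}

\section{Examples}\label{S:examples}

We construct an exit system for each language in part (ii) of the Main Theorem. Throughout, $\beta\ge2$. In the situation of (E2), the repetition $z$ begins inside $x$, because $\bt$ is admissible. Put $b=\ell+1-p$. Condition (E2) asks that
\begin{equation}\label{eq:border}
b\le|z|-2p.
\end{equation}
This is automatic if $b\le0$. If $b>0$, then $\bt_{[0,b)}$ occurs again in $\bt$ at position $p$. In (E3) we may assume that $T$ is large.

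\subsection{Languages with a spare letter}

\begin{proposition}\label{prop:spare}
If $k\ge3$ and $\cW$ is not the ternary square-free language, then $\cW$ has an exit system.
\end{proposition}

\begin{proof}
One of $\bm$ and $\bv$ is admissible and omits some letter $\star$. Call this word $\bs$. Let $\cT=\{\star\bs\}$, with head $\star$. Since $\star$ does not recur, $\star\bs$ is admissible and $b\le0$. This gives (E2), with no exceptional words.

Take a word in $\cW_n$ without $\star$, and replace any set of occurrences of its most frequent letter by $\star$. The result is in $\cW$, since a repetition in it would project to one in the original word. Each result arises in at most $k-1$ ways. So at most $(k-1)2^{-n/(k-1)}C_n$ words of $\cW_n$ omit $\star$, which gives (E1).

For (E3), choose $T_1,T_2\ge T$ such that $\bs_{T_1-1}$ and $\bs_{T_2-1}$ differ from $\bs_0$. Let
\[
M=\star\;\bs_{[0,T_1)}\;\star\;(\bs_{[0,T_2)})^R\;\star.
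\]
The first two letters of $M$ form a factor that occurs only once, and so do the last two. Hence a prefix or suffix with period $p$ has length at most $p+1$. A repetition containing one $\star$ must contain two, so it would be a prefix or a suffix. It follows that $M\in\cW$, and $M$ is a $T$-connector. The factor $11$ recurs in $\bm$, and $10$ recurs in $\bv$. So two consecutive values of $T_2$ are allowed, and they give connectors whose lengths differ by $1$.
\end{proof}

\subsection{Binary words}

\begin{proposition}\label{prop:binary}
If $k=2$ and every repetition of period $p$ is longer than $7p/3$, then $\cW$ has an exit system.
\end{proposition}

\begin{proof}
\emph{An auxiliary word.} Define the bi-infinite word $\bc$ by $\bc_{-i}=\bc_i=\bm_{22+i}$ for $i\ge0$. Thus
\[
\bc=\cdots1001011\;00100\;1101001\cdots.
\]
By (Q1), $00100$ is not a factor of $\bm$, so it occurs in $\bc$ only at the centre. A factor of $\bc$ with period $p$ which contains this occurrence has fewer than $p$ letters on each side of it. So its length is at most $2p+3$. Any other factor with period $p$ becomes a factor of $\bm$ when at most one letter is deleted, so its length is at most $2p+1$.

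We claim that $\bc$ is admissible. A repetition of the second kind has $p\le2$. Up to reversal it starts at position $-1$, where we read $01001$, so there is none. A repetition of the first kind has $p\le8$. Up to reversal it contains position $p$, so $\bc_{p-2}\bc_{p-1}\bc_p=001$. This forces $p=3$. The maximal factor of period $3$ at the centre is $1001001$, which is not a repetition.

\emph{Conditions (E1) and (E2).} There will be no exceptional words. If $\beta\ge3$, take $\cT=\{\bm\}$, with head $0$. Then (E1) is trivial, and (Q1) gives $b\le p\le|z|-2p$.

If $\beta<3$, let
\[
\bt^1=00\,\bm_{[22,\infty)}=0010011010011\cdots,\qquad
\bt^2=0\,\bm_{[2,\infty)}=0101001100101\cdots,
\]
with heads $001001$ and $01010$. Let $\cT$ consist of $\bt^1$ and its complement, together with $\bt^2$ and its complement if $01010\in\cW$. The word $\bt^1$ is a suffix of $\bc$, so it is admissible. In both words the first five letters never recur, so $b\le4$. A repetition in $\bt^2$ would have to be a prefix, and the only prefix with period $p$ and length greater than $2p$ is $01010$. So $\bt^2$ is admissible when it is used.

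Since $|z|-2p\ge\lfloor p/3\rfloor+1$, inequality \eqref{eq:border} holds for $p\ge9$. Suppose that $p\le8$, that $b>0$, and that $p+b$ exceeds the length of the head. The only possibilities for $(p,b)$ are $(7,1)$ for $\bt^1$, and $(5,1)$, $(5,2)$, $(8,1)$ for $\bt^2$. All of them satisfy \eqref{eq:border}.

A word in $\cW$ with no head avoids $000$, $01010$ and their complements. After its last letter is deleted, it also avoids $00100$ and $11011$. Successive occurrences of $00$ or $11$ are then at distance $2$ or $4$. Up to boundedly many letters at the ends, the word is therefore $\mu(y)$ for some $y$. We have $y\in\cW$, because $\mu$ maps repetitions to repetitions. So the growth rate in (E1) is at most $\sqrt\al$.

\emph{Condition (E3).} Every member of $\cT$ has the form $e\bs$, where $|e|\le2$ and $\bs$ is a suffix of $\mu^\infty(a)$ for a letter $a$. Consider two members $e\bs$ and $e'\bs'$, with letters $a$ and $a'$. Among $01,011,010,0110$ and their complements, there are two factors of $\bm$ that start with $a$, end with $a'$, and differ in length by $1$. Apply $\mu^J$, with $J$ large and even, and trim the ends. By (Q1), we obtain factors $Z_1,Z_2$ of $\bm$ that begin with $\bs_{[0,T)}$, end with $(\bs'_{[0,T)})^R$, and differ in length by $2^J$.

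By recurrence, there is also a word $Z_3=Y1Y'$ with the same first and last $T$ letters, such that $Y1$ and $1Y'$ are factors of $\bm$ and the displayed $1$ is the centre of a copy of $\bc_{-T}\cdots\bc_T$. In $Z_1$, all occurrences of $00$ and $11$ start at positions of the same parity. In $Z_3$, this parity changes once, at the centre. Hence $|Z_3|-|Z_1|$ is odd.

Let $M_i=eZ_i(e')^R$. The argument given for $\bc$ shows that a factor of $M_i$ with period $p$ has length at most $2p+7$. So a repetition in $M_i$ would have $p\le20$, and length at most $47$. For large $T$, such a factor occurs in $\bm$, in $\bc$, in $e\bs$ or in the reversal of $e'\bs'$, which is impossible. Since $\beta-\frac13\ge2$, the $M_i$ are $T$-connectors. Their lengths differ by $2^J$ and by an odd number, as required.
\end{proof}

\subsection{Ternary square-free words}\label{S:ternary}

Here no letter can be spared. Instead, we use a word whose first two letters are forced by the letters that follow them.

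\begin{proposition}\label{prop:ternary}
The ternary square-free language has an exit system.
\end{proposition}

\begin{proof}
Let
\[
\bt=010\,\bv_{[6,\infty)},\qquad w=\bt_{[0,14)}=01021012021020.
\]
Let $\cT$ consist of the six words $g\bt$, where $g$ is a permutation, with heads $gw$. Let $\iota$ exchange $0$ and $2$, and let $\kappa$ exchange $1$ and $2$. Note that $w^R=\kappa w$.

\emph{Forced letters.} In a square-free word,
\begin{equation}\label{eq:forced}
\begin{aligned}
&\text{a letter preceding }10210\text{ is }0,\\
&\text{and if two letters precede }0210120210\text{, the second is }1.
\end{aligned}
\end{equation}
For the first statement, the other letters give $11$ and $210210$. For the second, $0$ gives $00$. A $2$ would have to be preceded by $1$, to avoid $22$ and $0202$, and this gives $(120210)^2$. Since the factors of $\bv$ recur and $\bv$ avoids $010$, neither word in \eqref{eq:forced} is a factor of $\bv$.

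Let $y$ be a factor of $\bv$ that begins with $w_{[3,14)}$. We claim that $010y$ is square-free. A square would have to start at position $0$, $1$ or $2$. The words $010$, $10210$ and $0210120210$ found at these positions do not recur, so its period is at most $2$, $4$ or $9$ respectively. The first two cases are excluded by inspecting $w$. In the third, periods $1$ and $2$ fail at once. Otherwise, the second half starts with $021$ at a position at most $11$. This forces period $6$, and $021012\ne021020$. The claim follows. In particular, $\bt$ is admissible.

\emph{Condition (E2).} It suffices to treat $\bt$. Here $|z|=2p$, so we must exclude $b>0$. Since $010$ does not recur, $b\le2$. If $b\in\{1,2\}$, then $p\ge13$ and both halves of $z$ equal $\bt_{[b,b+p)}$. The first half begins with one of the words in \eqref{eq:forced}, and it ends with $\bt_{b-1}$. If at least two letters precede $z$, then \eqref{eq:forced} shows that the letter just before $z$ is also $\bt_{b-1}$. Moving $z$ one step to the left gives a square in $x\bt_{[0,\ell)}$, a contradiction. If fewer than two letters precede $z$, then $x$ consists of at most one letter followed by a prefix of $\bt_{[b,\infty)}$. We declare these words, and their permuted copies, exceptional.

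\emph{Condition (E1).} We use Pansiot's encoding \cite{Pansiot}, grouped into blocks as in \cite{ShurCircular}. The code of $u$ has $i$th letter $0$ if $u_i=u_{i+2}$, and $1$ otherwise. It determines a square-free word $u$ up to a permutation. The code avoids $00$ and $1111$, so apart from its ends it is a concatenation of the blocks
\[
\mathsf A=01,\qquad\mathsf B=011,\qquad\mathsf C=0111.
\]
The squares $(0102)^2$, $(201021)^2$ and $(01021012)^2$ have codes $010101$, $1011011011$ and $01110111011101$. These codes and their reversals exclude $\mathsf{AA}$, $\mathsf{BBB}$, $\mathsf{BBC}$, $\mathsf{CBB}$ and $\mathsf{CCC}$ away from the ends. The code of $w$ is $\mathsf{CBC}\,0$. So if $u$ contains no head, then $\mathsf{CBC}$ is excluded as well.

In that case, the blocks between two successive $\mathsf A$'s form one of
\[
\mathsf B,\qquad\mathsf{BB},\qquad\mathsf B^i\mathsf C^j\mathsf B^l\quad(i,l\in\{0,1\},\ j\in\{1,2\}).
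\]
Together with one $\mathsf A$, their generating function by length is
\[
G(s)=s^2\bigl(s^3+s^6+(1+s^3)^2(s^4+s^8)\bigr).
\]
We have $G(0.77)<0.5929\cdot1.673<1$. So the growth rate in (E1) is at most $1/0.77<1.3$, which is less than $\al$ by (Q3).

\emph{Simple connectors.} Let $J$ be large and even. For $y\in\{01,011,010,0110\}$, let $Z(y)$ be $\mu^J(y)$ with six letters deleted at each end. Put
\[
B(y)=010\;\partial Z(y)\;e,
\]
where $e=010$ if $y$ ends with $1$, and $e=212$ otherwise. This word has length $2^J|y|-7$ and begins with $\bt_{[0,T)}$. By (Q1), it ends with the reversal of $\bt_{[0,T)}$ in the first case, and of $\iota\bt_{[0,T)}$ in the second.

By the claim above and its mirror image, a square in $B(y)$ would meet both the initial $010$ and $e$. Its second half would then contain a copy of $0210120210$ inside $\partial Z(y)$, which is impossible. So $B(y)$ is square-free. The words $010$ and $212$, which we call the \emph{markers} of $B(y)$, occur in it only as a prefix or a suffix. Hence a prefix or suffix with period $p$ has length at most $p+3$. We thus have $T$-connectors from $\bt$ to $g\bt$ for $g\in H:=\{\mathrm{id},\iota\}$.

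\emph{Double connectors.} Take simple connectors $B_1$ and $B'$, from $\bt$ to $g_1\bt$ and to $g_2\bt$. Put $B_2=g_1\kappa B'$. Its markers are the permuted markers of $B'$, namely $\{020,121\}$ or $\{202,101\}$. The word $w'=g_1\kappa w$ is both a suffix of $B_1$ and a prefix of $B_2$. Let $D$ be obtained by overlapping $B_1$ and $B_2$ along $w'$.

A square in $D$ lies in neither $B_1$ nor $B_2$, so it contains this copy of $w'$. Suppose that its first half contains the first seven letters of $w'$. They then recur in $B_2$, giving a marker of $B_2$ which is neither a prefix nor a suffix. Otherwise, its second half contains the last seven letters of $w'$, and we get the same contradiction in $B_1$. So $D$ is square-free.

An occurrence of $w$ in $D$ other than the prefix cannot lie in $B_1$, so it lies in $B_2$. Since $w$ contains $101$ in its interior and ends with $020$, this occurrence must be a suffix of $D$. Hence a prefix of $D$ with period $p$ has length at most $p+14$. The argument for suffixes is symmetric. Thus $D$ is a $T$-connector from $\bt$ to $g_1\kappa g_2\bt$, and it has even length $|B_1|+|B'|-14$.

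\emph{Condition (E3).} Every permutation lies in $H\cup H\kappa H$. So, after permuting the alphabet, we have a $T$-connector between any two members of $\cT$. We use it as $M_1$. For $M_2,M_3,M_4$, take the corresponding permuted copies of $B(01)$, of $B(011)$, and of the double connector with $B_1=B'=B(01)$. Their lengths are
\[
2\cdot2^J-7,\qquad3\cdot2^J-7,\qquad4\cdot2^J-28.
\]
The differences $2^J$ and $2^{J+1}-21$ are coprime, which completes the proof.
\end{proof}

\end{document}
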